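\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Sat}{M_g^{\mathrm{Sat}}}
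\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\title{On the boundary of modular compactifications of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compactification of $M_{g,n}$ which is the good moduli space of a stack of reduced curves has boundary of pure codimension one, whatever singularities the curves have. This follows from a purity theorem over singular bases: in a flat proper family of reduced curves, the locus of smooth fibres is affine over the base. When non-reduced curves are allowed, we show that a projective modular compactification of $M_g$ still has a boundary divisor. In particular, for $g\geq 3$ the Satake compactification is not a moduli space of curves. The results hold in every characteristic.
\end{abstract}

\maketitle
\tableofcontents

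\section*{Introduction}

This paper deals with the following

\smallskip
\textbf{Question:} How small can the boundary be in a compactification of $M_{g,n}$ whose points still parametrise curves?
\smallskip

Many such compactifications are known besides that of Deligne and Mumford, see \cite{Sch,HH1,HH2,AFS} and the surveys \cite{FS,AHL}. Smyth \cite{Smy} posed the problem of classifying them, and solved it for proper stacks satisfying a stability hypothesis. The question asks for a constraint that holds for all of them.

The size of the boundary matters because a projective compactification with boundary of codimension $c$ yields complete subvarieties of $M_{g,n}$ of dimension $c-1$ through every point. For $g\geq 3$, the Satake compactification of $M_g$ has $c=2$ (see \cite[Chap.~2]{HM}). It is usually regarded as non-modular, because it sends many stable curves to one point. This is not an obstruction, however. A single cuspidal curve replaces a whole family of stable curves, and a good moduli space identifies non-isomorphic curves.

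We answer the question for reduced curves with arbitrary singularities: every component of the boundary is a divisor. For non-reduced curves we prove a weaker statement, which is enough to exclude the Satake compactification.

\subsection*{The classical case}
The stack of reduced curves with local complete intersection singularities is smooth, and the singular curves form a divisor in it, the discriminant. The stack of smooth curves is therefore the complement of a Cartier divisor, and the answer follows formally. For general singularities this argument is not available. Deformation spaces are singular, and the powers of the dualising sheaf are not flat. We will have to construct a substitute for the equation of the discriminant.

\subsection*{Moduli spaces of curves}
We work over an algebraically closed field $k$ and we fix $g\geq 2$. (For $g\leq 1$ the space $M_{g,n}$ is affine, so the question does not arise.) By a \emph{curve} we mean a proper one-dimensional scheme $X$ with $h^0(\cO_X)=1$ and $h^1(\cO_X)=g$. No condition is imposed on marked points.

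\begin{definition}\label{D:modular}
A \emph{compactification} of $M_{g,n}$ is a proper algebraic space $M$ containing $M_{g,n}$ as a dense open subspace. We call $M$ a \emph{moduli space of curves} if there exist
\begin{enumerate}[(i)]
\item an algebraic stack $\cU$, of finite type over $k$ and with affine diagonal, carrying a family of $n$-pointed curves, and
\item an adequate moduli space $\phi\colon\cU\to M$,
\end{enumerate}
with the following property. On the open substack $\cU^\circ$ where the curve is smooth and the marked points are distinct, $\phi$ is the classifying map $\cU^\circ\to M_{g,n}$, and this map is an adequate moduli space. If all the curves of the family are reduced, we call $M$ a \emph{moduli space of reduced curves}.
\end{definition}

Good moduli spaces \cite{Alp13} and Keel--Mori coarse moduli spaces are adequate \cite{Alp14}. In the main examples, $\cU$ is a substack of the stack of all curves and $\cU^\circ=\mathcal M_{g,n}$. The definition also allows extra data on the curves, as happens for GIT quotients of Hilbert schemes.

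\subsection*{Main results}
The first result answers the question for reduced curves.

\begin{theoremalpha}[=Theorem \ref{T:boundary}]\label{T:A}
Let $M$ be a compactification of $M_{g,n}$ which is a moduli space of reduced curves. Then the inclusion $M_{g,n}\hookrightarrow M$ is an affine morphism. In particular, $M\setminus M_{g,n}$ has pure codimension one.
\end{theoremalpha}

The second result allows multiple components and embedded points.

\begin{theoremalpha}[=Theorem \ref{T:Satake}]\label{T:B}
Assume that $g\geq 3$. If a projective compactification of $M_g$ is a moduli space of curves, then its boundary contains a divisor. In particular, the Satake compactification is not a moduli space of curves.
\end{theoremalpha}

Theorem \ref{T:A} is deduced in Section \ref{S:boundary} from the third result, which concerns a single family.

\begin{theoremalpha}[=Theorem \ref{T:affine} and Corollary \ref{C:purity}]\label{T:C}
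Let $\cX\to S$ be a family of reduced curves over a scheme of finite type over $k$, and let $S^\circ\subseteq S$ be the locus of smooth fibres. Then $S^\circ\hookrightarrow S$ is an affine morphism. If $S$ is irreducible and $S^\circ\neq\emptyset$, every component of $S\setminus S^\circ$ has codimension one.
\end{theoremalpha}

Here is the idea of the proof of Theorem \ref{T:C}. The Hodge line bundle $\lambda$ is defined on all of $S$, so we may assume that it is trivial. Mumford's isomorphism then trivialises the determinant of the bundle of $m$-canonical forms over $S^\circ$. After a twist, this bundle embeds in a trivial one, and its Pl\"ucker coordinates become regular functions on $S^\circ$. They play the role of a negative power of the discriminant: for a fixed large $m$, one of them has a pole along every arc that leaves $S^\circ$. The existence of the pole comes from an inequality for the plurigenera of normal surface singularities. The inequality is proved in Section \ref{S:pluri}, and the functions are constructed in Section \ref{S:affine}.

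The proof of Theorem \ref{T:B}, in Section \ref{S:Satake}, is independent. We remove from $\cU$ a Cartier divisor, so that only curves with semi-abelian Jacobian remain. If the boundary is small, the smaller stack still covers $M$. But finitely many Jacobians cannot account for all the degenerations lying over one point of $M$.

\subsection*{Relation with earlier work}
Purity of the degeneration locus of a family of curves was studied, under regularity assumptions, by Dolgachev \cite{Dol} and Ramanujam \cite{Ram}. Moret-Bailly \cite{MB} proved that a family of smooth curves extends across codimension two in a regular base. His theorem fails over normal bases, as the Satake compactification shows. Theorem \ref{T:C} says that in such a case there is no extension as a flat family of reduced curves either. We have not found Theorems \ref{T:A}--\ref{T:C} in the literature.

Several ideas in the proof are classical. Reading the discriminant off Mumford's isomorphism \cite{Mum} is due to Deligne, see \cite{Del,Sai}. The local plurigenera that we use were introduced by Kn\"oller \cite{Kno}. Bounding the geometric genus from below by the genera of exceptional cycles goes back to Wagreich \cite{Wag}. The combination $12p+Z^2+\delta$ behind Section \ref{S:pluri} is, up to a topological term, the one in Laufer's formula for the Milnor number \cite{Lau}. We choose the exceptional cycle by rounding at a random threshold, a standard device in combinatorial optimisation.

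\subsection*{Open questions}
\begin{enumerate}
\item Do Theorems \ref{T:A} and \ref{T:C} hold for non-reduced curves? Theorem \ref{T:B} gives one boundary divisor, and not purity.
\item Does Theorem \ref{T:B} hold if one admits connected one-dimensional schemes with $h^0(\cO_X)>1$? Our proof uses the local freeness of $R^1f_*\cO$.
\end{enumerate}

\section*{Notation and background}

The characteristic of $k$ is arbitrary. The length of a module is denoted by $\ell$, and we set
\[
N_m:=6m^2-6m+1=12\tbinom m2+1 .
\]

\subsection*{Notations for curves}
A \textbf{family of curves} $f\colon\cX\to S$ is a proper flat morphism of finite presentation, representable by algebraic spaces, whose geometric fibres are curves. Since $h^0(\cO)=1$ on the fibres, the sheaf $R^1f_*\cO_\cX$ is locally free of rank $g$ and commutes with base change. The \textbf{Hodge line bundle} is
\[
\lambda:=\det Rf_*\cO_\cX=(\det R^1f_*\cO_\cX)^{-1}.
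\]
We write $S^\circ$ for the locus of smooth fibres.

Let $R=k[[t]]$. A \emph{finite extension} of $R$ is its integral closure in a finite extension of its fraction field; it is again a power series ring. An \textbf{arc} in $S$ is a $k$-morphism $\Spec R\to S$ sending the generic point into $S^\circ$. A \textbf{smoothing} of a curve $X$ is a family $\cX\to\Spec R$ with smooth generic fibre and special fibre $X$. It is projective over $R$.

A \textbf{nodal model} of a smoothing is a proper birational morphism $\pi\colon\cY\to\cX$ such that $\cY$ is regular, its special fibre $Y$ is reduced and nodal, and $\pi$ contracts no $(-1)$-curve.

\begin{fact}\label{F:model}
After a finite extension of $R$, every smoothing has a nodal model.
\end{fact}
Indeed, after a finite extension $\cX$ is dominated by a semistable model \cite[\S2]{Liu}. Take its minimal resolution, and then contract the $(-1)$-curves that map to points of $\cX$. Both operations keep the special fibre reduced and nodal.

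\subsection*{Notations for determinants}
Let $\cF$ be a coherent sheaf on a proper $R$-scheme. We regard $d(\cF):=\det R\Gamma(\cF)$ as an $R$-lattice in the determinant of cohomology of the generic fibre. If $\cF'\subseteq\cF$ has finite colength, then
\begin{equation}\label{E:det1}
d(\cF')=t^{\ell(\cF/\cF')}\,d(\cF).
\end{equation}
If $\pi$ is a birational morphism between smoothings and $\cF$ is a coherent sheaf on its source, then
\begin{equation}\label{E:det2}
d(\cF)=t^{\ell(R^1\pi_*\cF)}\,d(\pi_*\cF).
\end{equation}

\begin{fact}[Mumford's isomorphism]\label{F:Mumford}
For every $m\geq 2$ there is an isomorphism $\det f_*\omega^{m}\cong\lambda^{N_m}$ on $\mathcal M_g$ with the following property. If $\cY$ is a regular smoothing of a reduced nodal curve with $\delta$ nodes, then it identifies
\[
d(\omega_{\cY/R}^m)=t^{\binom m2\delta}\,d(\cO_\cY)^{\otimes N_m}.
\]
\end{fact}
For the stable model this is \cite[Thm.~5.10]{Mum}; see \cite{Del,Sai} for arbitrary characteristic. The same formula holds for the minimal regular model, which is a crepant resolution of the stable one. Any other $\cY$ is obtained from the minimal regular model by repeatedly blowing up smooth points of the special fibre. Such a blow-up adds one node and preserves $d(\cO)$. By \eqref{E:det2}, it multiplies $d(\omega^m)$ by $t^{\binom m2}$.

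\subsection*{Notations for surfaces and stacks}

\begin{fact}[{\cite[\S10.1, in particular Thm.~10.4]{Kol}}]\label{F:surface}
Let $\pi\colon\cY\to\cX$ be a resolution of a normal surface.
\begin{enumerate}[(i)]
\item The intersection form on the exceptional curves is negative definite. An exceptional $\mathbb Q$-divisor $A$ such that $-A$ is $\pi$-nef is effective.
\item Let $L$ be a line bundle which is numerically equivalent over $\cX$ to $K_\cY+N+\Delta$, where $N$ is $\pi$-nef and $\Delta$ is exceptional with coefficients in $[0,1)$. Then $R^1\pi_*L=0$.
\end{enumerate}
\end{fact}

\begin{fact}\label{F:adequate}
Let $\cU$ be an algebraic stack of finite type over $k$ with affine diagonal, and let $\phi\colon\cU\to M$ be an adequate moduli space.
\begin{enumerate}[(i)]
\item The morphism $\phi$ is surjective and universally closed, and its fibre over a $k$-point has a unique closed point. The functor $\phi_*$ preserves coherence.
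\item If $j\colon\cW\to\cU$ is affine, then $\cW\to\Spec_M\phi_*j_*\cO_\cW$ is an adequate moduli space.
\item Suppose given $\Spec R\to M$ and a lift to $\cU$ of its generic point. After a finite extension of $R$, the lift extends to a morphism $\Spec R\to\cU$ that sends the closed point to the closed point of a fibre of $\phi$.
\end{enumerate}
\end{fact}
For (i) and (ii) see \cite[Thm.~5.3.1, Thm.~6.3.3 and Lemma~5.2.11]{Alp14}. For (iii) see \cite[Appendix~A]{AHLH}.

\section{The plurigenera of a smoothing}\label{S:pluri}

This section contains the local estimate on which Theorems \ref{T:A} and \ref{T:C} rest. We fix a smoothing $\cX$ of a \emph{reduced} curve $X$, together with a nodal model $\pi\colon\cY\to\cX$. The surface $\cX$ is Cohen--Macaulay, and it is smooth over $R$ outside finitely many points. Hence it is normal, and $\pi$ is its minimal resolution.

Write $K$ for a canonical divisor of $\cY/R$, and $\omega^{[m]}$ for the reflexive hull of $\Omega_{\cX/R}^{\otimes m}$. We attach the following numbers to this situation:
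\begin{itemize}
\item $\varepsilon:=\chi(\cO_{X^\nu})-\chi(\cO_X)$, where $X^\nu$ is the normalisation of $X$;
\item $\delta$, the number of nodes of $Y$;
\item $p:=\ell(R^1\pi_*\cO_\cY)$;
\item $\gamma_m:=\ell\bigl(\omega^{[m]}/\pi_*\cO_\cY(mK)\bigr)$.
\end{itemize}

\begin{proposition}\label{P:main}
If $X$ is singular and $m\geq\varepsilon+2$, then
\[
\gamma_m<N_m\,p+\tbinom m2\,\delta .
\]
\end{proposition}

The bound on $m$ depends only on $X$, and not on the smoothing. This is what will allow us to use finitely many functions in Section \ref{S:affine}.

The proof needs three lemmas and some more notation. Let $Y_v$ be the irreducible components of $Y$, and let $T$ be the sum of the exceptional ones. Since $\pi$ is minimal, $K$ is $\pi$-nef. Let $Z=\sum z_vY_v$ be the exceptional $\mathbb Q$-divisor such that
\[
(K+Z)\cdot Y_v=0\qquad\text{for every }Y_v\subseteq T .
\]
It is effective by Fact \ref{F:surface}(i). We set $z:=\max_v z_v$, so that $z=0$ if and only if $Z=0$.

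\begin{lemma}\label{L:degree}
We have $-Z^2\leq 2\varepsilon z$, and $h^0(T,\cO_T(mK))\leq 2m\varepsilon$ for every $m\geq1$.
\end{lemma}
\begin{proof}
Let $X'=Y-T$ and $c=X'\cdot T=-T^2$. The morphism $X'\to X$ is finite and birational. Moreover $\chi(\cO_X)=\chi(\cO_Y)=\chi(\cO_{X'})+\chi(\cO_T)-c$. Hence
\[
c-\chi(\cO_T)=\chi(\cO_{X'})-\chi(\cO_X)\leq\varepsilon .
\]
By adjunction, $K\cdot T=c-2\chi(\cO_T)\leq2\varepsilon-c$. As $K$ is $\pi$-nef, we get $-Z^2=K\cdot Z\leq z\,K\cdot T\leq2\varepsilon z$.

A nef line bundle of degree $e$ on a connected nodal curve has at most $e+1$ independent sections, as one sees by adding the components one at a time. Every connected component of $T$ meets $X'$, so there are at most $c$ of them. Therefore
\[
h^0(T,\cO_T(mK))\leq m(2\varepsilon-c)+c\leq2m\varepsilon .\qedhere
\]
\end{proof}

\begin{lemma}\label{L:genus}
We have $-Z^2+4z\leq 8p+\delta$.
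\end{lemma}
\begin{proof}
For $u\in[0,1)$, consider the effective exceptional divisor
\[
F_u:=\sum_v\lfloor z_v/2+u\rfloor\,Y_v .
\]
Its largest coefficient is $j=\lfloor z/2+u\rfloor$. Since $Y$ is reduced, $t$ vanishes to order one along every $Y_v$. So the functions $t^i$ with $0\leq i<j$ are linearly independent on $F_u$, and $h^0(\cO_{F_u})\geq j$.

The fibres of $\pi$ have dimension at most one, so $p\geq h^1(\cO_{F_u})$. By adjunction and the equality $K\cdot F_u=-Z\cdot F_u$, we obtain
\begin{equation}\label{E:pg}
p\ \geq\ j+\tfrac12F_u\cdot(F_u+K)\ =\ \lfloor z/2+u\rfloor+\tfrac12\bigl(F_u-\tfrac12Z\bigr)^2-\tfrac18Z^2 .
\end{equation}

We now average over $u$. For a vertical divisor $A=\sum a_vY_v$, the relations $Y\cdot Y_v=0$ give
\[
-A^2=\sum(a_v-a_w)^2 .
\]
The sum runs over the $\delta$ nodes of $Y$, and $Y_v,Y_w$ are the components containing the two branches of a node. For real numbers $x$ and $y$, the function $u\mapsto\lfloor x+u\rfloor-\lfloor y+u\rfloor$ on $[0,1)$ has mean $x-y$. Its values lie in a set of two consecutive integers, so its variance is at most $1/4$. Taking $x=z_v/2$ and $y=z_w/2$, we get
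\[
\int_0^1-\bigl(F_u-\tfrac12Z\bigr)^2\,du\leq\frac\delta4 .
\]
Integrating \eqref{E:pg} now gives $p\geq z/2-\delta/8-Z^2/8$.
\end{proof}

\begin{lemma}\label{L:pluri}
For every $m\geq 2$ we have $\gamma_m\leq\binom m2(-Z^2)+(2m+1)\varepsilon z$.
\end{lemma}
\begin{proof}
Let $F:=\lceil(m-1)Z\rceil$. We estimate separately the colengths of the two inclusions
\[
\pi_*\cO_\cY(mK)\subseteq\pi_*\cO_\cY(mK+F)\subseteq\omega^{[m]}.
\]

\emph{The first inclusion.} Write
\[
mK=K+(m-1)K,\qquad mK+F=K+(m-1)(K+Z)+\bigl(F-(m-1)Z\bigr).
\]
By Fact \ref{F:surface}(ii), $R^1\pi_*$ vanishes on both line bundles. Hence the colength is
\begin{align*}
\chi\bigl(\cO_F(mK+F)\bigr)&=\tfrac12F^2+\bigl(m-\tfrac12\bigr)K\cdot F\\
&=\tfrac12\bigl(F-(m-\tfrac12)Z\bigr)^2-\tfrac12\bigl(m-\tfrac12\bigr)^2Z^2 .
\end{align*}
The first summand in the last line is at most $0$, and $\frac12(m-\frac12)^2=\binom m2+\frac18$. By Lemma \ref{L:degree}, the colength is at most $\binom m2(-Z^2)+\varepsilon z/4$.

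\emph{The second inclusion.} Consider the $R$-modules of finite length
\[
Q:=\omega^{[m]}/\pi_*\cO_\cY(mK),\qquad Q':=\omega^{[m]}/\pi_*\cO_\cY(mK+F).
\]
Let $s$ be a nonzero local section of $\omega^{[m]}$. As a rational $m$-canonical form on $\cY$, it has divisor $B-P$, where $P$ is exceptional and $B$ is effective without exceptional components. For $Y_v\subseteq T$ we have $(mZ-P)\cdot Y_v=-B\cdot Y_v\leq0$. So $P\leq mZ$ by Fact \ref{F:surface}(i). Thus $P-F\leq Z$, and $t^{\lfloor z\rfloor}$ annihilates $Q'$.

Next we bound the number of generators of $Q$, which is the dimension of the kernel $Q[t]$ of multiplication by $t$. If $s$ represents an element of $Q[t]$, then $ts$ is a regular $m$-canonical form near $T$ that vanishes on $Y-T$. If it vanishes on $T$ as well, then it is divisible by $t$, because $Y$ is reduced. So $s\mapsto(ts)|_T$ is an injection $Q[t]\hookrightarrow H^0(T,\cO_T(mK))$. By Lemma \ref{L:degree}, the module $Q$ is generated by at most $2m\varepsilon$ elements, and so is its quotient $Q'$. Hence $\ell(Q')\leq2m\varepsilon z$.

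Adding the two estimates gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
Suppose first that $z=0$. Then $\gamma_m=0$ by Lemma \ref{L:pluri}. Moreover $\delta>0$: otherwise $Y$ would be smooth and irreducible, $\pi$ would be an isomorphism, and $X$ would be smooth. The inequality follows.

Suppose now that $z>0$. Lemmas \ref{L:pluri} and \ref{L:genus} give
\[
\gamma_m\leq\tbinom m2(8p+\delta)-\bigl(2m(m-1)-(2m+1)\varepsilon\bigr)z .
\]
Since $m\geq\varepsilon+2$, we have $2m(m-1)\geq2m\varepsilon+2m>(2m+1)\varepsilon$. We conclude because $8\binom m2\leq N_m$.
\end{proof}

\begin{example}
\begin{enumerate}[(i)]
\item Let $X$ have a single cusp, and let $T$ be an elliptic tail with $T^2=-1$. Then $Z=T$, $p=\delta=1$ and $\gamma_m=\binom m2+1$. The two sides in Proposition \ref{P:main} differ by $12\binom m2$, and $12$ is the order of vanishing of the discriminant of $y^2=x^3+at^4x+bt^6$.
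\item Let the only singularity of $X$ be the union of the $r\geq3$ coordinate axes, and let $\cX$ have there the cone over a rational normal curve of degree $r$. Then $p=0$, $\delta=r$ and $Z=(1-2/r)T$. Lemma \ref{L:genus} reads $r-4/r\leq r$, so the coefficient of $\delta$ in it cannot be lowered.
\end{enumerate}
\end{example}

\section{The smooth locus of a family of reduced curves}\label{S:affine}

In this section we turn Proposition \ref{P:main} into regular functions on the smooth locus, and we prove the following result.

\begin{theorem}\label{T:affine}
Let $f\colon\cX\to S$ be a family of reduced curves over a scheme of finite type over $k$. Then $S^\circ\hookrightarrow S$ is an affine morphism.
\end{theorem}

The functions are provided by the next proposition.

\begin{proposition}\label{P:functions}
Let $f$ be as in Theorem \ref{T:affine}, and let $s\in S(k)$. After replacing $S$ by an affine \'etale neighbourhood of $s$, there are finitely many functions $h_I\in H^0(S^\circ,\cO)$ with the following property. Along every arc in $S$ whose special fibre is singular, some $h_I$ has a pole.
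\end{proposition}
\begin{proof}
\emph{Step 1: the construction.}
After passing to an affine \'etale neighbourhood of $s$, we can choose sections of $f$ that lie in the smooth locus of $f$ and meet every component of $\cX_s$. Let $\Sigma$ be their sum, and let $\sigma$ be its relative degree. After shrinking $S$, the Cartier divisor $\Sigma$ is relatively ample. Every fibre then has at most $\sigma$ irreducible components, so its invariant $\varepsilon$ is at most $g+\sigma-1$. We fix
\[
m:=g+\sigma+1 .
\]

Choose a positive multiple $D$ of $\Sigma$ which is relatively very ample and satisfies
\begin{equation}\label{E:vanishing}
R^1f_*\bigl(\Omega_{\cX/S}^{\otimes m}(D)\bigr)=0 .
\end{equation}
This vanishing is preserved by base change, because the fibres have dimension one. Set $r:=(2m-1)(g-1)+\deg D$. Since $D$ is finite and flat over $S$ and lies in the smooth locus of $f$, the sheaves
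\[
\cH:=f_*\bigl(\Omega_{\cX/S}^{\otimes m}(D)|_{D}\bigr),\qquad
\cG:=f_*\bigl(\Omega_{\cX/S}^{\otimes m}(D)|_{rD}\bigr)
\]
are vector bundles on the whole of $S$. We shrink $S$ once more and fix trivialisations of $\lambda$, $\cH$ and $\cG$.

Over $S^\circ$, the sheaf $\cE:=f_*(\omega^m(D))$ is a vector bundle of rank $r$. It sits in an exact sequence $0\to f_*\omega^m\to\cE\to\cH\to0$. By Fact \ref{F:Mumford},
\[
\det\cE\cong\bigl(\lambda^{N_m}\otimes\det\cH\bigr)|_{S^\circ}.
\]
So our trivialisations determine a generator $e$ of $\det\cE$. Restriction to $rD$ gives a homomorphism $\cE\to\cG|_{S^\circ}$. We define the functions $h_I$ to be the coordinates of the image of $e$ in $\bigwedge^r\cG|_{S^\circ}$.

\emph{Step 2: the lattice measured by the $h_I$.}
Fix an arc in $S$ whose special fibre $X$ is singular, and let $\cX_R$ be the corresponding smoothing. Having a pole is not affected by finite extensions of $R$. So, by Fact \ref{F:model}, we may assume that there is a nodal model $\pi\colon\cY\to\cX_R$. We use the notation of Section \ref{S:pluri}, and we set
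\[
\cF:=\omega^{[m]}(D),\qquad\cF_0:=\cF/t\cF .
\]
We claim that $H^1(\cF)=0$, and that the restriction map $H^0(\cF)\to\cG_R$ is injective modulo $t$.

The natural map $\Omega_{\cX_R/R}^{\otimes m}(D)\to\cF$ is an isomorphism outside finitely many points. So \eqref{E:vanishing} gives $H^1(\cF)=0$. Hence $H^0(\cF)$ is free of rank $r$, and its reduction modulo $t$ is $H^0(\cF_0)$.

The sheaf $\cF_0$ on $X$ is torsion-free, because $\cF$ is reflexive. Suppose that a nonzero section of $\cF_0$ vanishes on $rD$. Since $X$ is reduced, it gives an injection $\cO_{X_1}(rD)\hookrightarrow\cF_0$, where $X_1$ is a nonempty union of components of $X$. But $D$ is very ample, so
\[
h^0(\cO_{X_1}(rD))\geq r+1>h^0(\cF_0).
\]
This contradiction proves the claim.

It follows that a generator of $\det H^0(\cF)=d(\cF)$ maps to a primitive vector of $\bigwedge^r\cG_R$. Therefore, if $b$ is the integer such that $d(\cF)=t^bRe$, then
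\[
\min_I\ord_th_I=-b .
\]

\emph{Step 3: the computation of $b$.}
The exact sequence $0\to\omega^{[m]}\to\cF\to\cF|_D\to0$ gives
\[
d(\cF)=d(\omega^{[m]})\otimes\det\cH_R .
\]
We saw in the proof of Lemma \ref{L:pluri} that $R^1\pi_*\cO_\cY(mK)=0$. So \eqref{E:det1}, \eqref{E:det2} and Fact \ref{F:Mumford} give
\[
d(\omega^{[m]})=t^{-\gamma_m}\,d(\omega_{\cY/R}^m)=t^{\binom m2\delta-\gamma_m}\,d(\cO_\cY)^{\otimes N_m}.
\]
Since $\cX_R$ is normal, \eqref{E:det2} also gives $d(\cO_\cY)=t^p\lambda_R$. On the generic fibre, these identifications are the ones that were used to define $e$. Hence
\[
b=N_m\,p+\tbinom m2\delta-\gamma_m .
\]
As $m\geq\varepsilon+2$, Proposition \ref{P:main} shows that $b>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:affine}]
The statement is \'etale local on $S$. So we may assume that $S=\Spec A$ is as in Proposition \ref{P:functions}, and we must show that $S^\circ$ is affine. A noetherian scheme is affine if its reduced irreducible components are affine. So we may also assume that $S$ is integral and that $S^\circ\neq\emptyset$.

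Let $A'\subseteq H^0(S^\circ,\cO)$ be the $A$-algebra generated by the $h_I$, and let $S':=\Spec A'$. This is an integral scheme of finite type over $k$, and $S'\to S$ is an isomorphism over $S^\circ$.

Suppose that $S'$ has a closed point $s'$ that does not lie over $S^\circ$. Choose an integral curve in $S'$ that passes through $s'$ and meets $S^\circ$. Normalise it, and complete it at a point over $s'$. This gives an arc in $S$, with singular special fibre, along which every $h_I$ is regular. That contradicts Proposition \ref{P:functions}. Hence $S^\circ=S'$.
\end{proof}

The complement of a dense open subscheme of a noetherian scheme has pure codimension one whenever the inclusion is affine \cite[Cor.~21.12.7]{EGA}. We deduce:

\begin{cor}\label{C:purity}
In the situation of Theorem \ref{T:affine}, assume that $S$ is irreducible and that $S^\circ\neq\emptyset$. Then every irreducible component of $S\setminus S^\circ$ has codimension one.
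\end{cor}

\begin{remark}
The corollary fails for families of reduced surfaces, even over a smooth base. The hyperplane sections of the Segre threefold $\mathbb P^1\times\mathbb P^2\subset\mathbb P^5$ are all reduced. The singular ones correspond to the $2\times3$ matrices of rank one, which have codimension two.
\end{remark}

\section{The boundary of a moduli space of reduced curves}\label{S:boundary}

We now pass from families to their moduli spaces.

\begin{theorem}\label{T:boundary}
Let $M$ be a compactification of $M_{g,n}$ which is a moduli space of reduced curves. Then $M_{g,n}\hookrightarrow M$ is affine, and $M\setminus M_{g,n}$ has pure codimension one.
\end{theorem}
\begin{proof}
Let $\phi\colon\cU\to M$ be as in Definition \ref{D:modular}. By Theorem \ref{T:affine}, applied to a smooth atlas, the open substack where the curve is smooth is affine over $\cU$. On this substack, the locus where two given marked points coincide is the zero locus of a section of a line bundle. Hence $j\colon\cU^\circ\hookrightarrow\cU$ is affine.

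Let $W:=\Spec_M\phi_*j_*\cO_{\cU^\circ}$. By Fact \ref{F:adequate}, the morphism $\cU^\circ\to W$ is surjective. So the affine morphism $W\to M$ factors through the open subspace $M_{g,n}$. Over $M_{g,n}$ it is an isomorphism, because $\cU^\circ\to M_{g,n}$ is an adequate moduli space. Hence $W=M_{g,n}$. The last assertion follows from \cite[Cor.~21.12.7]{EGA}, applied to an \'etale cover of $M$.
\end{proof}

The theorem excludes compactifications by looking only at the underlying space.

\begin{cor}\label{C:examples}
\noindent
\begin{enumerate}[(i)]
\item Assume that $g\geq3$. Let $M$ be the normalisation of the closure of the Jacobian locus in any compactification of $A_g$, for instance the perfect cone or the second Voronoi compactification. Then $M$ is not a moduli space of reduced curves.
\item Let $M$ be a moduli space of reduced curves, and suppose that the identity of $M_{g,n}$ extends to a morphism $\overline M_{g,n}\to M$. Then every contracted boundary divisor maps into the image of a boundary divisor that is not contracted.
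\end{enumerate}
\end{cor}
\begin{proof}
In (i), the part of the boundary lying over $A_g$ is nonempty, and it is finite over the locus of products of Jacobians. That locus has dimension $3g-5$, so the boundary does not have pure codimension one. Part (ii) is a restatement of purity.
\end{proof}

\section{Non-reduced curves and the Satake compactification}\label{S:Satake}

In this section $g\geq3$ and $n=0$, and curves need not be reduced.

Let $\Sat$ be the normalisation of the closure of the Jacobian locus in the minimal compactification $A_g^*$ of $A_g$. It is a projective compactification of $M_g$ whose boundary has codimension two. We use the following consequences of \cite[Thm.~V.2.3]{FC}:
\begin{itemize}
\item There is a morphism $\tau\colon\overline{\mathcal M}_g\to\Sat$, and an ample line bundle $L$ with $\tau^*L=\lambda^q$ for some $q>0$.
\item The image of a stable curve in $A_g^*$ depends only on the polarised Jacobian of its normalisation.
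\end{itemize}

\begin{theorem}\label{T:Satake}
Let $M$ be a projective compactification of $M_g$ whose boundary has codimension at least two. Then $M$ is not a moduli space of curves.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{L:unique}
The normalisation $M^\nu$ of such a compactification is $\Sat$.
\end{lemma}
\begin{proof}
The group $\Pic(M_g)\otimes\mathbb Q$ is generated by $\lambda$, by \cite{Har} in characteristic zero and by \cite{Mor} in positive characteristic. So there are an ample line bundle $H$ on $M^\nu$ and an integer $a$ such that $H$ and $L^a$ agree on $M_g$. Both varieties are normal, and both boundaries have codimension at least two. Hence $H$ and $L^a$ have the same section ring. This forces $a>0$ and $M^\nu=\Sat$.
\end{proof}

\begin{lemma}\label{L:Hodge}
Let $\cX$ be a smoothing of a curve $X$, and let $\cY$ be a nodal model with special fibre $Y$. Then $d(\cO_\cY)=t^c\,d(\cO_\cX)$ with $c\geq0$. If $c=0$, then the pull-back $\Pic^0(X)\to\Pic^0(Y)$ is an \'etale isogeny.
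\end{lemma}
\begin{proof}
The pull-back $\alpha\colon H^1(\cO_\cX)\to H^1(\cO_\cY)$ is a map of free $R$-modules of rank $g$, and it is generically an isomorphism. The two lattices in the statement are the duals of the determinants of these modules. Hence $c=\ord_t\det\alpha\geq0$.

If $c=0$, then $H^1(\cO_X)\to H^1(\cO_Y)$ is an isomorphism. This map is the differential of the homomorphism $\Pic^0(X)\to\Pic^0(Y)$ of smooth connected algebraic groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Satake}]
Suppose that $\phi\colon\cU\to M$ is as in Definition \ref{D:modular}. Adequate moduli spaces are stable under flat base change, so we may assume that $k$ is uncountable.

Choose an irreducible component of $\cU^\circ$ that dominates $M_g$, and let $\cV$ be the normalisation of its closure in $\cU$. Then $\cV\to\cU$ is finite. By Fact \ref{F:adequate}(i), the morphism $\cV^\circ\to M_g$ is surjective, and the direct image $\mathcal B$ of its structure sheaf is coherent. The sheaf $\mathcal B$ is torsion-free, because $\cV$ is integral. By Lemma \ref{L:unique}, the morphism $\cV\to M$ lifts to $\psi\colon\cV\to\Sat$.

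\emph{Step 1: removing a Cartier divisor.}
On $\cV^\circ$ we have an isomorphism $\theta\colon\psi^*L\to\lambda^q$. Consider an arc in $\cV$, and extend $R$ so that it has a nodal model $\cY$. Since $\Sat$ is separated, $\psi$ agrees along the arc with $\tau$ applied to the stable model. So the pull-back of $L$ is the lattice $d(\cO_\cY)^{\otimes q}$. By Lemma \ref{L:Hodge}, $\theta$ has order $qc\geq0$ along the arc.

As $\cV$ is normal, it follows that $\theta$ extends to a homomorphism of line bundles on $\cV$. Let $\cW\supseteq\cV^\circ$ be the open substack where it does not vanish. Then $\cW\to\cU$ is affine, and $c=0$ for every arc in $\cW$.

\emph{Step 2: the moduli space of $\cW$ is finite over $M$.}
By Fact \ref{F:adequate}(ii), $\cW$ has an adequate moduli space $W=\Spec_M\mathcal A$, where $\mathcal A$ is the direct image of $\cO_\cW$. Let $\iota\colon M_g\hookrightarrow M$ be the inclusion. Since $\cV^\circ$ is dense in the integral stack $\cW$, we have $\mathcal A\subseteq\iota_*\mathcal B$.

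The torsion-free coherent sheaf $\mathcal B$ embeds into a finite direct sum of powers of $L|_{M_g}$. The direct images of these on $\Sat$ are the same powers of $L$, because the boundary has codimension two. Hence $\iota_*\mathcal B$ is coherent, and so is $\mathcal A$. Thus $W\to M$ is finite.

\emph{Step 3: counting Jacobians.}
Fix a smooth curve $C$ of genus $g-1$, with Jacobian $J$. For distinct points $x,y\in C$, let $C_{x,y}$ be the stable curve obtained by identifying them. These curves have the same image in $A_g^*$, and they form a connected family. So they map to a single point of $\Sat$, and hence to a single point $\mu\in M$. By Step 2 and Fact \ref{F:adequate}(i), the fibre of $\cW$ over $\mu$ has finitely many closed points. Let $X_1,\dots,X_s$ be the corresponding curves.

Take a smoothing of $C_{x,y}$. After a finite extension of $R$, its generic point lifts to $\cV^\circ$. The resulting point of $W$ extends to $\Spec R$, since $W\to M$ is finite. By Fact \ref{F:adequate}(iii) and Fact \ref{F:model}, after a further extension we obtain an arc in $\cW$ that has a nodal model and whose special fibre is some $X_i$. Its stable reduction is $C_{x,y}$. Contracting unstable rational components does not change $\Pic^0$. So Step 1 and Lemma \ref{L:Hodge} give an \'etale isogeny
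\[
\Pic^0(X_i)\longrightarrow\Pic^0(C_{x,y}).
\]

The target is the extension of $J$ by $\mathbb G_m$ with class $\cO_C(x-y)\in J^\vee\cong J$. In particular, the source is semi-abelian, and so it has only countably many finite \'etale subgroups. Hence the groups $\Pic^0(C_{x,y})$ fall into countably many isomorphism classes. Each isomorphism class accounts for countably many extension classes, because $J$ and $\mathbb G_m$ have countably many group automorphisms. But $\cO_C(x-y)$ takes uncountably many values. This is a contradiction.
\end{proof}

\end{document}
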